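\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Dimension-free regularity for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a regularity theory for the Ricci flow whose constants do not depend on the dimension. The main result is that the pointed Nash entropy controls the full curvature tensor pointwise: $\min\{\tau^2|\Rm|^2,1\}\leq C|\cN(\tau)|$ for an absolute constant $C$. We also find a single $\eps>0$ such that, in all dimensions, every positive Einstein manifold other than the round sphere has at most $e^{-\eps}$ times the maximal volume, and every nonflat Ricci shrinker and every singular point of a Ricci limit flow has density at most $e^{-\eps}$.\\
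The proof takes place on path space. The Nash entropy measures how badly the noise driving a Brownian motion can be recovered from its endpoint, and we show that curvature obstructs this recovery. To localize the argument we prove a new Harnack inequality for the Nash entropy. The same ideas give dimension-free hitting and occupancy estimates.
\end{abstract}

\maketitle

\section{Introduction}

Let $(g_t)_{t\in I}$ be a solution of the Ricci flow,
\begin{equation}
\partial_t g_t=-2\Rc(g_t),
\end{equation}
on a closed manifold $M$ of dimension $n\geq 2$. Write $K$ for its heat kernel and $d\nu_{x;s}=K(x;\cdot,s)\,d\Vol_{g_s}$ for the conjugate heat kernel measure based at a space-time point $x=(p,t)$. The Nash entropy at $x$ is the nonpositive quantity
\begin{equation}\label{def_nash}
\cN_x(\tau)=-\int_M\log K(x;\cdot,t-\tau)\,d\nu_{x;t-\tau}-\frac n2\big(1+\log(4\pi\tau)\big).
\end{equation}

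\bigskip

The regularity theory of the Ricci flow rests on the principle that curvature is bounded where the entropy is almost Euclidean. This goes back to Perelman's pseudolocality theorem \cite{Per}; see also \cite{Wang,HP}. In its pointwise form, proved by Hein-Naber \cite{HeinNaber} under additional hypotheses and by Bamler \cite[Theorem 10.2]{Bam_ent} in general, it says that $\cN_x(\tau)\geq-\eps_n$ implies $|\Rm|(x)\leq \eps_n^{-2}\tau^{-1}$. Its rigid counterparts are the gap theorems of Anderson \cite{And} for Ricci-flat and Einstein manifolds and of Yokota \cite{Yok} for shrinking solitons; see also \cite{LW,ChanZhang}. These results are proved by contradiction and compactness in a fixed dimension, and their proofs leave open whether $\eps_n\to 0$ as $n\to\infty$. The same dependence on $n$ is inherited by Bamler's partial regularity theory \cite{Bam_str} and its refinements \cite{FL}.

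\bigskip

On the other hand, there is a description of the Ricci flow in which the dimension never appears. Haslhofer-Naber \cite{HN} characterized the flow by a gradient estimate on the path space of Brownian motion, and proposed this estimate as the definition of a weak solution. Choi-Haslhofer \cite{CH} proved that it holds on all noncollapsed Ricci limit flows. Their proof uses Bamler's regularity theory to show that Brownian motion avoids the singular set. It is natural to ask whether one can go the other way, and derive regularity from analysis on path space.

\bigskip

In this paper we show that one can, and that the resulting theory is independent of the dimension. A constant is called \emph{absolute} if it depends on nothing, in particular not on $n$. All norms are Hilbert-Schmidt norms, so that $|\Rm|^2=\sum R_{ijkl}^2$. Our main theorem is the following.

\begin{theorem}[entropy controls curvature]\label{thm_main}
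There is an absolute constant $C_0<\infty$ such that every Ricci flow $(g_{t'})_{t'\in[t-\tau,t]}$ on a closed manifold of any dimension satisfies, at every point $x=(p,t)$,
\begin{equation}\label{eq_main}
\min\big\{\tau^2|\Rm|^2(x),\,1\big\}\leq C_0\,|\cN_x(\tau)|.
\end{equation}
\end{theorem}

Only the entropy at the single point $x$ enters. The power of $|\Rm|$ is optimal, since $\cN_x(\tau)=O(\tau^2)$ as $\tau\to0$ on any fixed flow. To see what has to be overcome, consider the round sphere $S^n$ one unit of time before its extinction. Both sides of \eqref{eq_main} stay bounded as $n\to\infty$. However, $R$ and $|\Rc|^2$ are of order $n$, and Brownian motion travels a distance of order $\sqrt{n}$ in unit time. So the proof can use neither a bound for the Ricci tensor nor cutoff functions built from the distance.

Recall that a complete shrinker, normalized by $\Rc+\nabla^2f=\tfrac12g$ and $R+|\nabla f|^2=f$, has density $\Theta=(4\pi)^{-n/2}\int e^{-f}$. Our second result is a gap that is uniform over all dimensions.

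\begin{theorem}[universal gap]\label{thm_gap}
There is an absolute constant $\eps>0$ such that the following hold for all $n\geq 2$.
\begin{enumerate}[(i)]
\item If $(N^n,g)$ is closed with $\Rc=(n-1)g$, and is not isometric to the unit sphere, then $\Vol(N)\leq e^{-\eps}\Vol(S^n)$.
\item Every complete Ricci-flat manifold other than $\R^n$ has asymptotic volume ratio at most $e^{-\eps}$.
\item Every complete nonflat gradient shrinking soliton has $\Theta\leq e^{-\eps}$.
\item Every singular point $x$ of a noncollapsed Ricci limit flow satisfies $\cN_x(\tau)\leq-\eps$ at all scales $\tau$.
\end{enumerate}
\end{theorem}

By Stirling's formula $\Theta(S^n)\to\sqrt{2/e}$, as noted by Cao-Hamilton-Ilmanen \cite{CHI}. The volume ratio of the Einstein product $S^k\times S^k$ equals $\Theta(S^k)^2/\Theta(S^{2k})$, and has the same limit. So the best constant in (i) and in (iii) is at most $\tfrac12(1-\log2)$, and Theorem \ref{thm_gap} gives the correct order of magnitude in $n$. We do not determine the best constant; ours can be computed from the proof but is much smaller. The closest dimension-free statement known to us is the density bound of Ilmanen-White \cite{IW} for topologically nontrivial area-minimizing cones, whose proof is unrelated.

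Theorem \ref{thm_main} (entropy controls curvature) also yields an existence time in terms of Perelman's $\mu$-functional, and a hitting estimate for the Brownian motion $X_\sigma$ of the flow.

\begin{corollary}[lifespan and hitting estimate]\label{cor_hit}
For Ricci flows on closed manifolds of any dimension the following hold.
\begin{itemize}
\item If $\mu(g_0,\tau)\geq-\delta>-1/C_0$ for all $\tau\in(0,T]$, then the flow starting at $g_0$ exists on $[0,T]$ and satisfies $t|\Rm|\leq\sqrt{C_0\delta}$.
\item For every $\lambda\in(0,1]$ we have
\begin{equation}
\Prob_x\big[(\tau-\sigma)|\Rm|(X_\sigma)\geq\lambda\textrm{ for some }\sigma\in[0,\tau)\big]\leq C_0\lambda^{-2}|\cN_x(\tau)|.
\end{equation}
\end{itemize}
\end{corollary}

When the entropy is bounded but not small, we obtain partial regularity.

\begin{theorem}[dimension-free partial regularity]\label{thm_partial}
Let $Y\geq 1$, and let $(g_t)_{t\in[0,2]}$ be a Ricci flow on a closed manifold such that $\cN\geq-Y$ at all points and all scales $\tau\leq 1$. Then for every $x=(p,2)$ and $r\in(0,1]$ we have
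\begin{equation}
\E_x\left[\int_0^1 1_{\{|\Rm|(X_\sigma)\geq r^{-2}\}}\,d\sigma\right]\leq 3C_0Y\,r^{\frac{1}{25Y}}.
\end{equation}
\end{theorem}

The occupancy estimate in \cite{CH} has the much better exponent $4-\delta$, but its constant depends on $n$ in an unknown way. Our proof does not use the structure theory from \cite{Bam_str}.\\

The key to these results is the following observation. Brownian motion is driven by a Euclidean noise $W_\sigma$. In $\R^n$ the value $W_\tau$ can be read off from the endpoint $X_\tau$. In general, Bismut's formula \cite{Bis} shows that the error of the best possible guess is the rate at which Nash entropy is lost:
\begin{equation}\label{eq_key}
\inf_{u:M\to\R^n}\E_x\big|W_\tau-u(X_\tau)\big|^2=-4\tau^2\,(\partial_t-\Delta)\cN,
\end{equation}
where the initial time $t-\tau$ is held fixed on the right hand side. If the error is small, then the gradient of the heat flow of $u$ is an almost parallel orthonormal frame along most Brownian paths. This forces its third derivatives to be small, and these detect the curvature. Each step is an $L^2$-estimate for a martingale, so the dimension does not enter. The martingales are those of \cite{HN,Ken}. The use of third derivatives of almost linear functions to bound curvature is inspired by Jiang-Naber \cite{JN}.

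To localize this argument we build cutoff functions out of the entropy itself. This requires a gradient estimate without dimensional constants.

\begin{theorem}[Harnack inequality for the Nash entropy]\label{thm_harnack}
Every Ricci flow on a closed manifold satisfies
\begin{equation}
|\nabla_p\,\cN_{(p,t)}(\tau)|^2\leq-\partial_\tau\cN_{(p,t)}(\tau).
\end{equation}
\end{theorem}

The right hand side is at most $\frac{n}{2\tau}-\min R(\cdot,t-\tau)$, so this sharpens Bamler's gradient estimate \cite[Theorem 5.9]{Bam_ent}.\\

The paper has three further sections. Section \ref{sec_local} contains the argument on path space. In Section \ref{sec_reg} we prove Theorem \ref{thm_harnack} (Harnack inequality for the Nash entropy), Theorem \ref{thm_main} (entropy controls curvature) and Theorem \ref{thm_partial} (dimension-free partial regularity). In Section \ref{sec_gap} we prove Theorem \ref{thm_gap} (universal gap).

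\bigskip

\section{Curvature estimate via path space}\label{sec_local}

\subsection{Notation and preliminaries}\label{sec_prel}

All manifolds are connected. The letter $C$ denotes absolute constants that may change between lines, and $\ft(x)$ is the time of a space-time point $x$. We call a Ricci flow \emph{admissible} if it is of one of the following types:
\begin{enumerate}[(a)]
\item a flow on a closed manifold;
\item a complete ancient flow with bounded curvature;
\item the static flow on a Ricci-flat cone $((0,\infty)\times N,dr^2+r^2g_N)$, where $N$ is closed and of dimension at least two.
\end{enumerate}
Types (b) and (c) are needed only in Section \ref{sec_gap}.

We write $\Box=\nabla_{\ft}-\Delta$, where $\nabla_{\ft}=\partial_t$ on functions, and on tensors $\nabla_{\ft}$ is the metric-compatible time derivative given by Uhlenbeck's trick. If $\Box u=0$, then
\begin{equation}\label{eq_evol}
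\Box\nabla u=0,\qquad \Box\nabla^2u=2\Rm(\nabla^2u),\qquad \Box\Rm=Q(\Rm).
\end{equation}
Here $\Rm(h)_{ij}=R_{ikjl}h_{kl}$, and $Q(\Rm)_{ijkl}=2(B_{ijkl}-B_{ijlk}+B_{ikjl}-B_{iljk})$ with $B_{ijkl}=R_{piqj}R_{pkql}$, see \cite{Ham}. The Ricci tensor does not occur in \eqref{eq_evol}. The Cauchy-Schwarz inequality gives $|\Rm(h)|\leq|\Rm||h|$ and $|Q(\Rm)|\leq 8|\Rm|^2$, and hence
\begin{align}
\Box|\nabla^2u|^2&\leq-2|\nabla^3u|^2+4|\Rm||\nabla^2u|^2,\label{eq_hess}\\
\Box|\Rm|^2&\leq-2|\nabla\Rm|^2+16|\Rm|^3.\label{eq_rm}
\end{align}

\bigskip

Next, we recall Brownian motion from \cite{ACT,HN}. Given $x=(p,t)$ and an orthonormal frame $U_0$ at $x$, one solves a stochastic differential equation on the frame bundle, driven by an $\R^n$-valued Brownian motion $W_\sigma$ with $dW^i\,dW^j=2\delta^{ij}d\sigma$. The solution $U_\sigma$ is a parallel frame along a process $X_\sigma\in M\times\{t-\sigma\}$, whose law at time $\sigma$ is $\nu_{x;t-\sigma}$. If $T_\sigma$ denotes the components of a tensor field $T$ in the frame $U_\sigma$, then Ito's formula reads
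\begin{equation}\label{eq_ito}
dT_\sigma=(\nabla_jT)_\sigma\,dW^j_\sigma-(\Box T)_\sigma\,d\sigma.
\end{equation}
In particular, smooth functions $\varphi$ with compact support in space satisfy
\begin{equation}\label{eq_mean}
\frac{d}{d\sigma}\E_x[\varphi(X_\sigma)]=-\E_x[\Box\varphi(X_\sigma)].
\end{equation}

It will be convenient to parametrize the entropy by the initial time. For $s<t$ and $\tau=t-s$ we set
\begin{equation}
E_s(x):=-\cN_x(\tau),\qquad D_s(x):=\frac{n}{2\tau}-\int_M|\nabla_p\log K(p,t;\cdot,s)|^2\,d\nu_{x;s}.
\end{equation}
Admissible flows have the following standard properties.
\begin{enumerate}[(P1)]
\item Brownian motion does not explode, and heat flows with initial data in $C_c^\infty(M)$ are smooth and have bounded gradient.
\item $E_s(x)$ is nonincreasing in $s$, and tends to $0$ as $s\nearrow t$.
\item $E_s$ is smooth on $\{\ft>s\}$, and $\Box E_s=D_s$.
\end{enumerate}
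Property (P3) follows by integrating $\Box(K\log K)=-|\nabla K|^2/K$ in the last variable. For type (a) see \cite[Section 5]{Bam_ent}, and for type (b) see \cite[Appendix A]{Bam_fund}. In type (c) the vertex is polar and the completed cone is an $\mathrm{RCD}(0,n)$ space \cite{Ket}. So the Bakry-\'Emery gradient estimate gives (P1) and the Li-Yau inequality \cite{Jiang} gives the monotonicity in (P2). The Gaussian bounds for $K$ and $\nabla K$ from \cite{JLZ} justify passing limits and derivatives under the integral.

We will see in a moment that $D_s\geq0$. By (P2), (P3) and \eqref{eq_ito}, the process $E_s(X_\sigma)+\int_0^\sigma D_s(X_{\sigma'})\,d\sigma'$ is then a nonnegative local martingale. Hence
\begin{equation}\label{eq_super}
E_s(x)\geq\E_x\left[E_s(X_\zeta)+\int_0^\zeta D_s(X_\sigma)\,d\sigma\right]
\end{equation}
for all stopping times $\zeta\leq T<\tau$. If $M$ is closed, then equality holds. Moreover, in that case $E_s\to0$ uniformly as $\ft\searrow s$, so equality holds for all stopping times $\zeta\leq\tau$.

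\bigskip

\subsection{Recovering the noise from the endpoint}

Fix a point $x$ of an admissible flow, a frame $U_0$ at $x$, and a time $s=\ft(x)-\tau$. By a \emph{test map} we mean an $\R^n$-valued heat flow $u=(u^1,\ldots,u^n)$ with $u(\cdot,s)\in C_c^\infty$. We associate to it the error $m(u)$, the $n\times n$ matrix $G_\sigma$, and the function $q$ given by
\begin{equation}
m(u):=\E_x|W_\tau-u(X_\tau)|^2,\quad (G_\sigma)^i_j:=(\nabla_ju^i)_\sigma,\quad q(\sigma):=\E_x|G_\sigma-I|^2.
\end{equation}

\begin{lemma}[recovery of the noise]\label{lem_noise}
For every test map, $G_\sigma$ is a bounded martingale, and
\begin{equation}\label{eq_q}
q'(\sigma)=2\E_x|\nabla^2u|^2(X_\sigma),\qquad \tau\, q(\tau/2)\leq m(u).
\end{equation}
Moreover, $\inf_u m(u)=4\tau^2D_s(x)$. If $M$ is closed, the infimum is attained.
\end{lemma}

\begin{proof}
By \eqref{eq_evol} and \eqref{eq_ito} we have
\begin{equation}\label{eq_du}
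du(X_\sigma)=G_\sigma\,dW_\sigma,\qquad d(G_\sigma)^i_j=(\nabla_k\nabla_ju^i)_\sigma\,dW^k_\sigma.
\end{equation}
Since $G_\sigma$ is bounded by (P1), it is a martingale. This is the gradient representation formula from \cite{HN,CH}. The formula for $q'$ is the Ito isometry. In particular, $q$ is nondecreasing. Applying the Ito isometry to $u(X_\tau)-W_\tau=u(x)+\int_0^\tau(G_\sigma-I)\,dW_\sigma$ we get
\[
m(u)=|u(x)|^2+2\int_0^\tau q(\sigma)\,d\sigma\geq\tau\, q(\tau/2).
\]
Finally, let $\xi:M\to\R^n$ be given by the components of $\nabla_p\log K(p,t;\cdot,s)$ in the frame $U_0$. Since $G$ is a martingale, \eqref{eq_du} yields
\[
\E_x\langle W_\tau,u(X_\tau)\rangle=2\tau\,\mathrm{tr}\,G_0=2\tau\int_M\langle u,\xi\rangle\,d\nu_{x;s}.
\]
Together with $\E_x|W_\tau|^2=2n\tau$ this gives
\[
m(u)=\int_M|u-2\tau\xi|^2\,d\nu_{x;s}+4\tau^2D_s(x).
\]
Since $C_c^\infty$ is dense in $L^2(\nu_{x;s})$, the lemma follows.
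\end{proof}

\bigskip

\subsection{Proof of the local curvature estimate}

In this subsection we prove a version of \eqref{eq_main} under an a priori curvature bound.

\begin{definition}[$\tau$-cutoff]
A smooth function $\chi:M\times[t-\tau,t]\to[0,1]$ with compact support is called a \emph{$\tau$-cutoff} if
\begin{equation}
|\nabla\chi|^2\leq\tau^{-1},\qquad\Box\chi\leq\tau^{-1},\qquad |\Rm|\leq\tau^{-1}\ \textrm{ on }\{\chi>0\}.
\end{equation}
\end{definition}

Note that only an upper bound for $\Box\chi$ is required.

\begin{theorem}[local curvature estimate]\label{thm_local}
There is an absolute constant $C_1\geq1$ such that for every admissible flow, every $\tau$-cutoff $\chi$, and every $x=(p,t)$ we have
\begin{equation}
\chi^6(x)\,\tau^2|\Rm|^2(x)\leq C_1|\cN_x(\tau)|.
\end{equation}
\end{theorem}

\begin{proof}
After rescaling and shifting time we may assume $t=\tau=1$.

\begin{claim}[mean value inequality]\label{claim_mv}
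If $k\in\{4,6\}$, $\ft(y)\in[\frac12,1]$ and $T\in[\frac18,\frac12]$, then
\begin{equation}
(\chi^k|\Rm|^2)(y)\leq C\int_0^T\E_y\big[(\chi^{k-2}|\Rm|^2)(X_\sigma)\big]\,d\sigma.
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
We have $\Box\chi^k\leq k\chi^{k-1}$ and
\[
-2\langle\nabla\chi^k,\nabla|\Rm|^2\rangle\leq 2\chi^k|\nabla\Rm|^2+2k^2\chi^{k-2}|\Rm|^2.
\]
Together with \eqref{eq_rm} this gives $\Box(\chi^k|\Rm|^2)\leq C\chi^{k-2}|\Rm|^2$. Now integrate \eqref{eq_mean} from $0$ to $\sigma$, and average over $\sigma\in[0,T]$.
\end{proof}

The heart of the proof is the following pointwise bound.

\begin{claim}[curvature obstructs recovery]\label{claim_obs}
If $\ft(y)\in[\frac12,1]$, then
\begin{equation}
(\chi^4|\Rm|^2)(y)\leq CD_0(y).
\end{equation}
\end{claim}

\begin{proof}[Proof of the claim]
Let $u$ be any test map for the point $y$ and the initial time $0$, and set $T=\ft(y)/2\in[\frac14,\frac12]$. All functions below are evaluated at $X_\sigma$, and norms of derivatives of $u$ include the sum over the components. By \eqref{eq_hess} we have
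\begin{align*}
\Box(\chi^2|\nabla^2u|^2)&\leq-2\chi^2|\nabla^3u|^2+6|\nabla^2u|^2+8\chi|\nabla^2u||\nabla^3u|\\
&\leq-\chi^2|\nabla^3u|^2+22|\nabla^2u|^2.
\end{align*}
We insert this in \eqref{eq_mean}, multiply by $T-\sigma$, and integrate by parts over $[0,T]$. The boundary term at $\sigma=0$ has a favorable sign, so
\begin{equation}\label{eq_third}
\frac T2\int_0^{T/2}\E_y\big[\chi^2|\nabla^3u|^2\big]\,d\sigma\leq(1+22T)\int_0^T\E_y|\nabla^2u|^2\,d\sigma\leq 6q(T),
\end{equation}
where we used \eqref{eq_q} in the last step.

Next, regard $\Rm$ in the frame $U_\sigma$ as a matrix with row index $(a,b,c)$ and column index $j$. The Ricci identity says that
\[
\nabla_a\nabla_b\nabla_cu^i-\nabla_b\nabla_a\nabla_cu^i=\pm R_{abcj}\nabla_ju^i,
\]
and thus $|\Rm\, G_\sigma^{\top}|\leq2|\nabla^3u|$. Since the Hilbert-Schmidt norm is submultiplicative, on $\{\chi>0\}$ we infer that
\begin{equation}\label{eq_ricci_id}
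|\Rm|\leq|\Rm\, G_\sigma^{\top}|+|\Rm||G_\sigma-I|\leq2|\nabla^3u|+|G_\sigma-I|.
\end{equation}
Combining Claim \ref{claim_mv} (mean value inequality) on $[0,T/2]$ with \eqref{eq_ricci_id}, \eqref{eq_third} and \eqref{eq_q}, we obtain
\[
(\chi^4|\Rm|^2)(y)\leq C\int_0^{T/2}\Big(\E_y\big[\chi^2|\nabla^3u|^2\big]+q(\sigma)\Big)d\sigma\leq Cq(T)\leq Cm(u).
\]
Taking the infimum over $u$, the claim follows from Lemma \ref{lem_noise} (recovery of the noise).
\end{proof}

Finally, using the two claims and then \eqref{eq_super}, we conclude that
\[
(\chi^6|\Rm|^2)(x)\leq C\,\E_x\int_0^{1/2}(\chi^4|\Rm|^2)(X_\sigma)\,d\sigma\leq C\,\E_x\int_0^{1/2}D_0(X_\sigma)\,d\sigma\leq CE_0(x).
\]
This proves the theorem.
\end{proof}

\bigskip

\section{Nash entropy and regularity}\label{sec_reg}

Throughout this section $M$ is closed.

\subsection{Harnack inequality for the Nash entropy}

Fix $x=(p,t)$. We abbreviate $\nu_\sigma=\nu_{x;t-\sigma}$, write $K(x;\cdot,t-\sigma)=(4\pi\sigma)^{-n/2}e^{-f}$, and set
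\begin{equation}
S=\Rc+\nabla^2f-\frac{g}{2\sigma},\qquad w=\sigma(2\Delta f-|\nabla f|^2+R)+f-n.
\end{equation}
Perelman's entropy $\cW_x(\sigma)=\int w\,d\nu_\sigma$ satisfies
\begin{equation}\label{eq_perelman}
(\sigma\cN_x)'=\cW_x,\qquad \cW_x'=-2\sigma\int_M|S|^2\,d\nu_\sigma,\qquad \cN_x(0)=\cW_x(0)=0,
\end{equation}
see \cite{Per,HeinNaber} and \cite[Proposition 5.2]{Bam_ent}. In particular,
\begin{equation}\label{eq_mu}
\cN_x(\tau)\geq\cW_x(\tau)\geq\mu(g_{t-\tau},\tau).
\end{equation}
Moreover, the contracted Bianchi identity gives
\begin{equation}\label{eq_bianchi}
\nabla w=2\sigma\big(\mathrm{div}\,S-S(\nabla f,\cdot)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_harnack}]
Fix a unit vector $v\in T_pM$, and denote by $\partial_v$ the derivative with respect to the base point. The function $\xi=\partial_v\log K(x;\cdot,t-\sigma)$ has mean zero with respect to $\nu_\sigma$. So there is a unique function $\phi_\sigma$ of mean zero, depending smoothly on $\sigma>0$, such that
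\[
-\Delta\phi_\sigma+\langle\nabla f,\nabla\phi_\sigma\rangle=\xi.
\]

\begin{claim}[dissipation]\label{claim_diss}
We have $\displaystyle 2\int_0^\tau\int_M|\nabla^2\phi_\sigma|^2\,d\nu_\sigma\,d\sigma\leq1$.
\end{claim}

\begin{proof}[Proof of the claim]
Consider the quantity
\[
A(\sigma):=\int_M|\nabla\phi_\sigma|^2\,d\nu_\sigma=\max_{h}\int_M\big(2h\xi-|\nabla h|^2\big)\,d\nu_\sigma,
\]
which is the heat kernel metric of Gigli-Mantegazza \cite{GM} evaluated on $v$. Fix $\sigma_0\in(0,\tau]$, and let $h$ be the heat flow that starts from $\phi_{\sigma_0}$ at time $t-\sigma_0$. For $\sigma\leq\sigma_0$ we have $\int h\xi\,d\nu_\sigma=\partial_vh(x)$. Hence
\begin{equation}\label{eq_env}
A(\sigma)\geq2\partial_vh(x)-\int_M|\nabla h|^2\,d\nu_\sigma,
\end{equation}
with equality at $\sigma=\sigma_0$. Furthermore, \eqref{eq_evol} and \eqref{eq_mean} give
\[
\frac{d}{d\sigma}\int_M|\nabla h|^2\,d\nu_\sigma=2\int_M|\nabla^2h|^2\,d\nu_\sigma.
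\]
Comparing left derivatives in \eqref{eq_env} at $\sigma_0$, we get
\[
A'(\sigma_0)\leq-2\int_M|\nabla^2\phi_{\sigma_0}|^2\,d\nu_{\sigma_0}.
\]
We also get $0\leq A(\sigma_0)\leq2|\nabla h|(x)-|\nabla h|^2(x)\leq1$. Integrating in $\sigma_0$ yields the claim.
\end{proof}

To proceed, we write
\[
\cW_x(\sigma)=\int_M\Big(\sigma\frac{|\nabla K|^2}{K}+\sigma RK-K\log K\Big)d\Vol-\frac n2\log(4\pi\sigma)-n,
\]
where the gradient is taken in the integration variable. Since $\partial_vK=\xi K$ has integral zero, the first variation is $\partial_v\cW_x=\int w\xi\,d\nu_\sigma$. Integrating by parts twice and using \eqref{eq_bianchi}, we infer that
\begin{equation}\label{eq_dW}
\partial_v\cW_x(\sigma)=\int_M\langle\nabla w,\nabla\phi_\sigma\rangle\,d\nu_\sigma=-2\sigma\int_M\langle S,\nabla^2\phi_\sigma\rangle\,d\nu_\sigma.
\end{equation}
By \cite[Theorem 5.9]{Bam_ent} we have $\partial_v\cN_x(\sigma)=O(\sigma^{-1/2})$ as $\sigma\to0$. So we may integrate $(\sigma\partial_v\cN_x)'=\partial_v\cW_x$ over $(0,\tau]$ without a boundary term at $0$. By \eqref{eq_dW}, the Cauchy-Schwarz inequality and Claim \ref{claim_diss} (dissipation), this gives
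\[
\tau^2|\partial_v\cN_x(\tau)|^2\leq2\int_0^\tau\sigma^2\int_M|S|^2\,d\nu_\sigma\,d\sigma.
\]
By \eqref{eq_perelman} the right hand side equals
\[
-\int_0^\tau\sigma\cW_x'(\sigma)\,d\sigma=\tau\cN_x(\tau)-\tau\cW_x(\tau)=-\tau^2\cN_x'(\tau).
\]
Since $v$ was arbitrary, this proves the theorem.
\end{proof}

\bigskip

\subsection{Proof of the main estimate}

We now remove the a priori curvature bound from Theorem \ref{thm_local} (local curvature estimate).

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume $t=\tau=1$. Set $\gamma=1/(32C_1)$, and on $M\times(\frac14,1]$ consider the smooth functions
\begin{equation}
\Phi:=4\int_0^{1/4}e^{-E_s/\gamma}\,ds,\qquad\psi:=\Phi+\ft-\tfrac32.
\end{equation}

\begin{claim}[entropy cutoff]\label{claim_cut}
We have $\psi\leq\frac12$, $\Box\psi\leq1$ and $|\nabla\psi|^2\leq4/\gamma$. Moreover, if $\psi(y)>0$, then $\ft(y)>\frac12$ and $|\cN_y(\frac14)|\leq\gamma$.
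\end{claim}

\begin{proof}[Proof of the claim]
Since $E_s\geq 0$ we have $\Phi\leq1$. By (P3) we have
\[
\Box e^{-E_s/\gamma}=-e^{-E_s/\gamma}\big(\gamma^{-1}D_s+\gamma^{-2}|\nabla E_s|^2\big)\leq0.
\]
This gives the first two bounds. Theorem \ref{thm_harnack} (Harnack inequality for the Nash entropy) says that $|\nabla E_s|^2\leq-\partial_sE_s$. Hence
\[
|\nabla\Phi|^2\leq\frac{16}{\gamma^2}\int_0^{1/4}e^{-E_s/\gamma}\,ds\int_0^{1/4}e^{-E_s/\gamma}(-\partial_sE_s)\,ds\leq\frac{16}{\gamma^2}\cdot\frac14\cdot\gamma,
\]
since the second integrand is the $s$-derivative of $\gamma e^{-E_s/\gamma}$. Finally, if $\psi(y)>0$, then $\ft(y)>\frac12$ and $\Phi(y)>\frac12$. By (P2) this implies $|\cN_y(\frac14)|\leq E_{1/4}(y)\leq\gamma\log2$.
\end{proof}

Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$. For $a\in(0,\frac12]$ set $\chi_a=\eta(\psi/a)$. Since $\eta'\geq0$, Claim \ref{claim_cut} (entropy cutoff) provides an absolute constant $L\geq4$ such that
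\[
|\nabla\chi_a|^2\leq La^{-2},\qquad\Box\chi_a\leq La^{-2}.
\]
Now consider
\[
B:=\max_{M\times[1/2,1]}\psi_+^2|\Rm|,\qquad \tau_a:=\frac{a^2}{\max\{L,4B\}}\leq\frac1{16}.
\]
On $\{\chi_a>0\}$ we have $|\Rm|\leq4Ba^{-2}$. So $\chi_a$ is a $\tau_a$-cutoff on every time interval of length $\tau_a$ in $(\frac14,1]$. Theorem \ref{thm_local} (local curvature estimate) thus shows that
\begin{equation}\label{eq_pick}
\tau_a^2|\Rm|^2(y)\leq C_1|\cN_y(\tau_a)|\qquad\textrm{whenever }a=\psi(y)>0.
\end{equation}

We use this twice. First, suppose that $4B\geq L$, and let $y$ be a point where the maximum $B$ is attained. Then the left hand side of \eqref{eq_pick} equals $\frac1{16}$, while the right hand side is at most $C_1\gamma=\frac1{32}$. This contradiction shows that $4B<L$, and hence $\tau_a=a^2/L$.

Second, suppose that $|\cN_x(1)|\leq\gamma/10$. Then $\Phi(x)\geq\frac9{10}$ by (P2), so $a=\psi(x)\geq\frac25$, and \eqref{eq_pick} gives
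\[
|\Rm|^2(x)\leq40C_1L^2\,|\cN_x(1)|.
\]
In the remaining case we have $1\leq\frac{10}{\gamma}|\cN_x(1)|$. So the theorem holds with $C_0=\max\{40C_1L^2,10/\gamma\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_hit}]
By \eqref{eq_mu} we have $|\cN_{(p,t)}(t)|\leq\delta$ for $t\leq T$, as long as the flow exists. Since $C_0\delta<1$, \eqref{eq_main} gives $t^2|\Rm|^2\leq C_0\delta$, so the flow extends to $[0,T]$.

For the second assertion let $s=\ft(x)-\tau$. By \eqref{eq_main}, on the event in question the process $E_s(X_\sigma)$ reaches the level $\lambda^2/C_0$. Applying \eqref{eq_super} to the first time when this happens yields the estimate.
\end{proof}

\bigskip

\subsection{Partial regularity}

By \eqref{eq_super}, the entropy at a point is the expected integral of $D_s$ along Brownian paths. We now show that it is also controlled by the value of $D_s$ at the point itself.

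\begin{proposition}[reverse inequality]\label{prop_rev}
Let $x=(p,t)$ and $Y\geq1$, and suppose that $E_{t-\tau/2}\leq Y$ on $M\times(t-\tau/2,t]$. Then
\begin{equation}
E_{t-\tau/2}(x)\leq24Y\,\tau D_{t-\tau}(x).
\end{equation}
\end{proposition}

\begin{proof}
Set $T=\tau/2$ and $s=t-T$. Let $u$ be the optimal test map for the point $x$ and the initial time $t-\tau$. By Lemma \ref{lem_noise} (recovery of the noise) we have $q(T)\leq4\tau D_{t-\tau}(x)$. Consider the stopping time
\[
\zeta:=T\wedge\inf\{\sigma\geq0:|G_\sigma-I|\geq\tfrac12\}.
\]
Doob's inequality gives $\Prob_x[\zeta<T]\leq4q(T)$, and thus $\E_x[E_s(X_\zeta)]\leq4Yq(T)$.

Fix $\sigma<T$, and condition on the path up to time $\sigma$. On the event $\{\sigma<\zeta\}$ the operator norm of $G_\sigma^{-1}$ is at most $2$, and $G_\sigma^{-1}(u-u(X_\sigma))$ is a test map for the point $X_\sigma$ and the initial time $s$. By \eqref{eq_du} it recovers $W_T-W_\sigma$ up to the error $G_\sigma^{-1}\int_\sigma^T(G_{\rho}-G_\sigma)\,dW_{\rho}$. Since $G$ is a martingale, we have $\E_x|G_\rho-G_\sigma|^2=q(\rho)-q(\sigma)$. So the Markov property and Lemma \ref{lem_noise} yield
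\begin{align*}
4(T-\sigma)^2\,\E_x\big[1_{\{\sigma<\zeta\}}D_s(X_\sigma)\big]&\leq8\int_\sigma^T\big(q(\rho)-q(\sigma)\big)\,d\rho\\
&=8\int_\sigma^T(T-\rho)\,q'(\rho)\,d\rho.
\end{align*}
We divide by $4(T-\sigma)^2$ and integrate in $\sigma$. Since $\int_0^\rho(T-\sigma)^{-2}d\sigma\leq(T-\rho)^{-1}$, Fubini's theorem gives
\[
\E_x\int_0^\zeta D_s(X_\sigma)\,d\sigma\leq2q(T).
\]
Recalling that equality holds in \eqref{eq_super}, we conclude that $E_s(x)\leq(4Y+2)q(T)$. This implies the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_partial}]
We use hole filling. For $\tau\in(0,1]$ set
\[
\bar E(t,s):=\int_ME_s(\cdot,t)\,d\nu_{x;t},\qquad e(\tau):=\int_1^2\bar E(t,t-\tau)\,dt.
\]
The function $e$ is nondecreasing and bounded by $Y$. By (P3) and \eqref{eq_mean} we have $\partial_t\bar E=\int D_s\,d\nu_{x;t}$. Integrating $\frac{d}{dt}\bar E(t,t-\tau)$ over $[1,2]$, we get
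\[
\int_1^2\int_MD_{t-\tau}\,d\nu_{x;t}\,dt=e'(\tau)+\bar E(2,2-\tau)-\bar E(1,1-\tau)\leq e'(\tau)+Y.
\]
Together with Proposition \ref{prop_rev} (reverse inequality) this gives
\begin{equation}\label{eq_hole}
e(\tau/2)\leq24Y\tau\,(e'(\tau)+Y).
\end{equation}
Let $\tau_j=4^{-j}$ and $e_j=e(\tau_j)$. Integrating \eqref{eq_hole} against $d\tau/\tau$ over $[\tau_j/2,\tau_j]$ we obtain
\[
e_{j+1}\leq35Y\big(e_j-e_{j+1}+\tfrac12Y\tau_j\big).
\]
Setting $\theta=35Y/(35Y+1)\geq\frac12$, it follows that $e_{j+1}+Y\tau_{j+1}\leq\theta(e_j+Y\tau_j)$. Hence $e_j\leq2Y\theta^j$. Since $\theta\leq4^{-1/(50Y)}$, we infer that $e(\tau)\leq3Y\tau^{1/(50Y)}$ for all $\tau\leq1$. Finally, by Theorem \ref{thm_main} (entropy controls curvature) we have $C_0|\cN_y(r^2)|\geq1$ wherever $|\Rm|(y)\geq r^{-2}$. So the expected occupancy time is at most $C_0e(r^2)$, which proves the theorem.
\end{proof}

\bigskip

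\section{Universal gap theorems}\label{sec_gap}

In this section we prove the four assertions of Theorem \ref{thm_gap} (universal gap). The constant $\eps$ is the smallest of the absolute constants obtained below. Some auxiliary choices depend on $n$, but they do not affect these constants.

\subsection{Einstein manifolds}

\begin{proof}[Proof of Theorem \ref{thm_gap}(i)]
Set $\theta=\Vol(N)/\Vol(S^n)$. Write $\Rm_N=\Rm_1+\mathrm{W}$, where $\Rm_1$ is the tensor of constant curvature one and $\mathrm{W}$ is the Weyl tensor. If $\mathrm{W}\equiv0$, then $N$ is a nontrivial quotient of $S^n$, and $\theta\leq\frac12$. So we may assume that $B:=\max|\mathrm{W}|>0$.

The Einstein condition and \eqref{eq_evol} give $\Delta\Rm_N+Q(\Rm_N)=2(n-1)\Rm_N$. Moreover, $Q(\Rm_1+\mathrm{W})=2(n-1)\Rm_1+Q(\mathrm{W})$, see e.g. \cite[Lemma 2.1]{BW}. Hence
\[
\Delta\mathrm{W}+Q(\mathrm{W})=2(n-1)\mathrm{W}.
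\]
At a maximum of $|\mathrm{W}|$ this implies $2(n-1)B^2\leq8B^3$, and in particular $B\geq\frac14$.

Consider the cone over $N$. It is an admissible flow of type (c), and its curvature is $|\Rm|=r^{-2}|\mathrm{W}|$. Let $x=(p,0)$ be a point with $r(p)=1$ and $|\Rm|(x)=B$.

\begin{claim}[entropy of the cone]\label{claim_cone}
We have $|\cN_x(\tau)|\leq-\log\theta$ for all $\tau>0$.
\end{claim}

\begin{proof}[Proof of the claim]
The heat kernel based at the vertex $o$ is $\theta^{-1}(4\pi\tau)^{-(n+1)/2}e^{-r^2/4\tau}$, so $\cN_o\equiv\log\theta$. By scaling, $\cN_x(\tau)$ equals the entropy at scale one at the dilated point $\tau^{-1/2}p$. As $\tau\to\infty$ this converges to $\cN_o(1)$, by continuity of the heat kernel, the Gaussian bounds and dominated convergence. The claim now follows from (P2).
\end{proof}

With $\eta$ as in the proof of Theorem \ref{thm_main}, set $\chi=\eta(r)\big(1-\eta(r/\Lambda)\big)$. The inner factor satisfies
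\[
\Box\eta(r)=-\eta''-\tfrac nr\eta'\leq-\eta'',
\]
so the term involving the dimension has a favorable sign. The outer factor contributes terms that tend to zero as $\Lambda\to\infty$. Hence, there is an absolute constant $L\geq1$ such that $|\nabla\chi|^2\leq L$ and $\Box\chi\leq L$ for $\Lambda$ large enough. Since $|\Rm|\leq4B$ on $\{\chi>0\}$, we see that $\chi$ is a $\tau$-cutoff for $\tau=1/\max\{4B,L\}$. From $B\geq\frac14$ we get $\tau B\geq1/(4L)$. Thus, Theorem \ref{thm_local} (local curvature estimate) and Claim \ref{claim_cone} (entropy of the cone) yield
\[
-\log\theta\geq\frac{1}{16C_1L^2}.\qedhere
\]
\end{proof}

\bigskip

\subsection{Ancient flows, shrinkers and Ricci-flat manifolds}

For a complete metric $g$ we set $\mu_*(g)=\inf_{\tau>0}\mu(g,\tau)$, where $\mu$ is defined using compactly supported test functions. The following result requires no curvature bound.

\begin{theorem}[gap for ancient flows]\label{thm_ancient}
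Every complete nonflat ancient Ricci flow $(M,g_t)_{t\leq0}$ satisfies $\inf_{t}\mu_*(g_t)\leq-1/(16C_1)$.
\end{theorem}

\begin{proof}
We may assume that $\delta:=-\inf_t\mu_*(g_t)$ is finite. We first reduce to bounded curvature by Perelman's point selection \cite[Section 10.1]{Per}. Fix $(p_0,t_0)$ with $|\Rm|(p_0,t_0)>0$, and let $A$ be large. Given $(p_k,t_k)$, set $Q_k=|\Rm|(p_k,t_k)$ and
\[
\Omega_k=\big\{(p,t):t\in[t_k-AQ_k^{-1},t_k],\ d_t(p_0,p)\leq d_{t_k}(p_0,p_k)+AQ_k^{-1/2}\big\}.
\]
If $\Omega_k$ contains a point with $|\Rm|>4Q_k$, we call it $(p_{k+1},t_{k+1})$. These points stay in a compact set, so the process stops at some $k$. By the distance distortion estimate \cite[Lemma 8.3]{Per}, the set $\Omega_k$ then contains a backwards parabolic ball around $(p_k,t_k)$ of radius $c(n)\sqrt{A}\,Q_k^{-1/2}$.

We rescale by $Q_k$ and let $A\to\infty$. Since the bound $\mu_*\geq-\delta$ implies noncollapsing \cite[Section 4]{Per}, a subsequence converges smoothly to a complete ancient flow with $|\Rm|\leq4$ and with $|\Rm|(x)=1$ at the base point. The bound $\mu_*\geq-\delta$ passes to this limit, which is admissible of type (b). Moreover, \eqref{eq_mu} holds for such flows \cite[Appendix A]{Bam_fund}, so $|\cN_x(\frac14)|\leq\delta$.

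Since the curvature and its derivatives are bounded, cutting off a smoothed distance function at a sufficiently large radius gives a $\frac14$-cutoff with $\chi(x)=1$. Theorem \ref{thm_local} (local curvature estimate) now yields $\frac1{16}\leq C_1\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}(ii) and (iii)]
A complete manifold with $\Rc=0$ and asymptotic volume ratio $\theta>0$ satisfies $\mu_*\geq\log\theta$, by the sharp log-Sobolev inequality from \cite{BKT}. If it is flat, then it is $\R^n$. Otherwise, we apply Theorem \ref{thm_ancient} (gap for ancient flows) to the static flow. This proves (ii).

Every complete shrinker satisfies $\mu_*=\log\Theta$ by Li-Wang \cite[Theorem 1.1]{LW}, which extends earlier work of Carrillo-Ni \cite{CN}. It generates a complete ancient flow whose time-slices are homothetic to it. So (iii) follows in the same way.
\end{proof}

\bigskip

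\subsection{Ricci limit flows}

Let $\mathcal X$ be a noncollapsed $\mathbb F$-limit of closed $n$-dimensional Ricci flows, as in \cite{Bam_comp,Bam_str,CH}. We recall from \cite[Section 2.2]{Bam_str} that $\cN_{x_i}(\tau)\to\cN_x(\tau)$ whenever $x_i\to x\in\mathcal X$, and that $x$ is regular if $\lim_{\tau\to0}\cN_x(\tau)=0$.

\begin{proof}[Proof of Theorem \ref{thm_gap}(iv)]
Suppose that $|\cN_x(\tau)|<1/C_0$ for some $\tau$. Choose $x_i\to x$, and let $r_i$ be the supremum of all $r\leq\sqrt{\tau}/2$ such that $|\Rm|\leq r^{-2}$ on the backwards parabolic ball $P_-(x_i;r)$.

Assume that $r_i\to0$ along a subsequence. Then there are points $y_i$ in the closure of $P_-(x_i;r_i)$ with $|\Rm|(y_i)\to\infty$. By \cite[Corollary 9.6]{Bam_ent} they lie in $P^*$ parabolic balls around $x_i$ whose radii tend to zero. So the variation bound for the Nash entropy \cite[Corollary 5.11]{Bam_ent} gives $\limsup_i|\cN_{y_i}(\tau/2)|\leq|\cN_x(\tau)|<1/C_0$. This contradicts Theorem \ref{thm_main} (entropy controls curvature).

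Hence $\inf_ir_i>0$. By \cite[Section 10]{Bam_ent} it follows that $\cN_{x_i}(\tau')\to0$ as $\tau'\to0$, uniformly in $i$. We conclude that $x$ is regular.
\end{proof}

\end{document}
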